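\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\boldsymbol E}
\newcommand{\bP}{\boldsymbol P}
\newcommand{\bU}{\boldsymbol U}
\newcommand{\eN}{\mathcal N}
\newcommand{\eA}{\mathcal A}
\newcommand{\eE}{\mathcal E}
\newcommand{\eP}{\mathcal P}
\newcommand{\eS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\bn}{\mathbf n}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

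\begin{document}

\title[The law of the number of critical points]{The law of the number of critical points of a random smooth function on a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bU_L$ be the span of the Laplace eigenfunctions with eigenvalues $\le L$ on a closed, connected Riemann manifold of dimension $m\ge 2$, and let $\eN_L$ be the number of critical points of a standard Gaussian element of $\bU_L$. Nicolaescu proved that $\bE(\eN_L)\sim C(m)\dim\bU_L$ and conjectured that $\var(\eN_L)/\bE(\eN_L)$ converges. We show that the error in his estimate is $O(L^{m/2-1})$, which is smaller than the remainder in Weyl's law. We show that every cumulant of $\eN_L$, divided by $\dim\bU_L$, has a limit depending only on $m$; this proves the conjecture. Finally, we prove a local limit theorem for $\eN_L$ and a Berry--Esseen bound of the optimal order. No assumption is made on the metric.
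\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemann manifold without boundary, of dimension $m\ge2$, with Laplacian $\Delta_g\ge 0$. For $L>0$ put
\[
\bU_L:=\bigoplus_{\mu\le L}\ker(\mu-\Delta_g),\qquad d(L):=\dim\bU_L .
\]
The $L^2$ inner product determines a standard Gaussian measure on $\bU_L$, and the number of critical points becomes a random variable $\eN_L$. The main theorem of Nicolaescu \cite{N} states that
\begin{equation}\label{eq:old}
\bE(\eN_L)\sim C(m)\,d(L)\quad\text{as } L\to\infty .
\end{equation}
The constant is\footnote{The formula printed in \cite{N} has $4\pi$ in place of the numerator $2$, because the Kac--Rice factor $(2\pi)^{-m/2}$ is omitted in the last step there. For $m=1$ our formula gives $\sqrt{3/5}$, the value quoted in \cite{N}.}
\[
C(m)=\Bigl(\frac{2}{m+4}\Bigr)^{m/2}\Gamma\Bigl(1+\frac m2\Bigr)\,\bE|\det X|,
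\]
where $X$ is the centered Gaussian symmetric matrix with $\bE X_{ij}X_{kl}=\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. The same paper conjectures that $\var(\eN_L)/\bE(\eN_L)$ has a finite limit $q(M,g)$.

We strengthen \eqref{eq:old} in three ways. The first concerns the remainder.

\begin{theorem}\label{th:mean}
For every $(M,g)$ as above,
\[
\bE(\eN_L)=C(m)\,d(L)+O\bigl(L^{\frac m2-1}\bigr).
\]
\end{theorem}

The method of \cite{N} gives only $O(L^{(m-1)/2})$, the size of the remainder in Weyl's law. Theorem \ref{th:mean} says that $\bE(\eN_L)$ reproduces the irregularities of $d(L)$ at that scale. For surfaces the error is $O(1)$. This is sharp: on the round $S^2$ it tends to $2-\frac{20}{3\sqrt3}$ (Appendix \ref{s:sphere}).

Next, \eqref{eq:old} is the case $p=1$ of a universal law for all the cumulants $\kappa_p$.

\begin{theorem}\label{th:cum}
For every $p\ge1$ there is a real number $C_p(m)$, depending only on $p$ and $m$, such that for every $(M,g)$
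\[
\lim_{L\to\infty}\frac{\kappa_p(\eN_L)}{d(L)}=C_p(m).
\]
In particular, the conjectured limit $q(M,g)$ exists and depends only on $m$. Moreover,
\begin{equation}\label{eq:q}
q(M,g)=\frac{C_2(m)}{C(m)}\ \ge\ \frac{2m(m^2+6m+16)}{(m+4)(m+6)(m+8)}\,C(m)>0 .
\end{equation}
\end{theorem}

Finally, we find the individual probabilities $\bP(\eN_L=n)$. For large $L$ the random function is almost surely Morse, so $\eN_L\equiv\chi(M)\bmod 2$. We show that parity is the only constraint.

\begin{theorem}\label{th:llt}
Put $\sigma_L^2:=\var(\eN_L)$. There are constants $c,C>0$, depending on $(M,g)$, such that for all large $L$ and all integers $n\equiv\chi(M)\bmod 2$,
\begin{equation}\label{eq:llt}
\Bigl|\,\bP(\eN_L=n)-\frac{2}{\sigma_L\sqrt{2\pi}}\exp\Bigl(-\frac{(n-\bE\eN_L)^2}{2\sigma_L^2}\Bigr)\Bigr|\le\frac{C}{d(L)} .
\end{equation}
Moreover,
\begin{equation}\label{eq:be}
\frac{c}{\sqrt{d(L)}}\le\sup_{x\in\bR}\Bigl|\,\bP\Bigl(\frac{\eN_L-\bE\eN_L}{\sigma_L}\le x\Bigr)-\int_{-\infty}^x\frac{e^{-s^2/2}}{\sqrt{2\pi}}\,ds\Bigr|\le\frac{C}{\sqrt{d(L)}} .
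\end{equation}
\end{theorem}

Theorem \ref{th:cum} gives $\bE(\eN_L-\bE\eN_L)^{2p}=O(d(L)^p)$ for all $p$. Distinct spaces $\bU_L$ have distinct dimensions, so the Borel--Cantelli lemma turns \eqref{eq:old} into an almost sure statement.

\begin{corollary}
Realize one random function for each of the distinct spaces $\bU_L$ on a common probability space, in any way. Then almost surely, for every $\ve>0$,
\[
\eN_L=C(m)\,d(L)+O\bigl(d(L)^{1-\frac2m}+d(L)^{\frac12+\ve}\bigr).
\]
\end{corollary}

Let us compare these statements with earlier work. Nicolaescu obtained variance asymptotics for random Fourier series on flat tori \cite{Ntorus} and a central limit theorem on $\bR^m$ \cite{Nclt}. Cammarota and Wigman \cite{CW} found the variance for spherical harmonics. Canzani and Hanin \cite{CH} bounded the variance of the number of critical points of monochromatic waves, under hypotheses on the geodesics. For the ensemble $\bU_L$ on an arbitrary manifold, Stecconi and Todino \cite{ST} recently found the order of magnitude of the variance of the nodal volume.

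The work closest to Theorem \ref{th:cum} is that of Ancona, Gass, Letendre and Stecconi \cite{AGLS}, which extends the one-dimensional results of Gass \cite{G1}. They treat fields on domains of $\bR^m$ whose rescaled covariances are dominated by one fixed function. They obtain the variance and a central limit theorem when this function is in $L^2$, and the limit of the $p$-th cumulant when it is in $L^{p/(p-1)}$. Our limiting covariance decays like $|x|^{-(m+1)/2}$, so the second condition fails for $p\ge 2m/(m-1)$ even in flat space. On a manifold the first condition is also unavailable. For example, antipodal points of a round sphere, at rescaled distance $r$, have correlation of size $1/r$.

As for rates, Huang, Su and Wang \cite{HSW} recently obtained the Wasserstein bound $O(n^{-1/2}\log^2n)$ for the zeros of trigonometric polynomials of degree $n$ in one variable. We know of no earlier local limit theorem for the number of critical points of a smooth Gaussian field.

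Our proofs replace pointwise decay of the covariance by the fact that it is the kernel of an orthogonal projection. For Theorem \ref{th:cum} we separate the points into clusters and use Kergin interpolation within each cluster. Both ideas come from \cite{AL,GS,G1,AGLS}. We then expand in the correlations between clusters. Since $u$ and $-u$ have the same critical points, only Eulerian graphs contribute, and these are controlled by operator norms through a special case of an inequality of Mingo and Speicher \cite{MS}.

For Theorem \ref{th:llt} we write the random function as $Y+Z$, where $Z$ is a sum of independent, well localized pieces. Given $Y$, the count is close to a sum of locally dependent variables. Its conditional mean is a smooth function of $Y$, to which we apply a variant of Chatterjee's second order Poincar\'e inequality \cite{Ch}. We also use stability and barrier arguments in the style of Nazarov and Sodin \cite{NS}, and the conditioning device of Dobrushin and Tirozzi \cite{DT}. The positivity of the variance comes from the second Wiener chaos, as in \cite{Nclt,G2}.

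We do not treat narrow spectral windows. We have checked the sharpness of Theorem \ref{th:mean} only for $m=2$, and we do not claim that the error in \eqref{eq:llt} is optimal.

Section \ref{s:kr} contains the spectral estimates and the integral formula used throughout. Sections \ref{s:mean}, \ref{s:cum} and \ref{s:llt} prove the three theorems. Appendix \ref{s:gauss} states the probabilistic results that we quote, Appendix \ref{s:trace} proves a trace estimate, and Appendix \ref{s:sphere} treats the round sphere.

\section*{Notations}

\begin{enumerate}
\item We put $\lambda:=L^{1/2}$ and \emph{replace $g$ by $\lambda^2g$}. Distances, balls $B(x,r)$, integrals, the inner product $(-,-)$, its norm $\|-\|$ and the Laplacian $\Delta=L^{-1}\Delta_g$ all refer to the new metric.
\item The new volume is $V$, and $\omega:=(2\pi)^{-m}\vol\{\xi\in\bR^m:|\xi|\le1\}$. Weyl's law reads $d(L)\sim\omega V$.
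\item $(\psi_j)$ is an orthonormal basis of $\bU:=\bU_L$ with $\Delta\psi_j=\mu_j\psi_j$, so $0\le\mu_j\le1$. The random function is $u=\sum_j\xi_j\psi_j$, with $\xi_j$ independent standard Gaussians.
\item $N(h)$ is the number of nondegenerate critical points of $h$, and $N:=N(u)$. For large $L$ it has the law of $\eN_L$.
\item $\|-\|_{L^q}$ is the norm of a random variable, and $\eS_m$ is the space of real symmetric $m\times m$ matrices.
\item Constants $c,C>0$ may depend on $(M,g)$ and on fixed parameters, but not on $\lambda$ or on points of $M$. Every estimate is asserted for $\lambda$ large in terms of these parameters. The exponents $A>0$ and $q\ge2$ are arbitrary and fixed.
\end{enumerate}

\section{Spectral estimates and a Kac--Rice formula}\label{s:kr}

\subsection{Local norms}
In normal coordinates the metric tends to the Euclidean one in $C^\infty_{\rm loc}$, uniformly in the center. Fix a maximal $1$-separated set $\eA\subset M$ and put $\la a,b\ra:=1+\dist(a,b)$. Then $|\eA|\asymp V$, and a ball of radius $r$ contains at most $C(1+r)^m$ points of $\eA$.

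Partition $M$ into Borel cells $Q_a$, $a\in\eA$, with $B(a,\frac12)\subset Q_a\subset B(a,1)$. To do this, assign each point outside the balls $B(a,\frac12)$ to the first ball $B(a,1)$ containing it. Each $\pa Q_a$ then lies in a bounded number of geodesic spheres of radii $\frac12$ and $1$. Let $N_a(h)$ be the number of nondegenerate critical points of $h$ in $Q_a$, and put $N_a:=N_a(u)$.

For fixed $k\ge3$ and $R\ge0$, let $\|h\|_a$ be the $C^k$ norm of $h$ on $B(a,R+2)$, in normal coordinates at $a$. Interior elliptic estimates give an integer $k'$ such that
\begin{equation}\label{eq:ell}
\|h\|_a^2\le C\sum_{i\le k'}\int_{B(a,R+3)}|\Delta^ih|^2,\qquad h\in C^\infty(M).
\end{equation}
Since $0\le\Delta\le1$ on $\bU$, we deduce
\begin{equation}\label{eq:bessel}
\sum_{a}\|h\|_a^2\le C\|h\|^2,\qquad h\in\bU .
\end{equation}
Dually, for $\ell\in\bU$,
\begin{equation}\label{eq:dual}
|(\ell,h)|\le\sum_a c_a\|h\|_a\ \ \forall h\in\bU\quad\Longrightarrow\quad\|\ell\|^2\le C\sum_ac_a^2 .
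\end{equation}
By \eqref{eq:bessel}, each functional $h\mapsto\Delta^ih(x)$ on $\bU$ has norm $\le C$. Thus \eqref{eq:ell} shows that for any random vector $X\in\bU$,
\begin{equation}\label{eq:weak}
\|(X,\ell)\|_{L^q}\le\|\ell\|\ \ \forall \ell\in\bU\quad\Longrightarrow\quad\bE\|X\|_a^q\le C .
\end{equation}

\subsection{Estimates of the spectral function}
For $\phi\in C([0,1])$ put
\[
K_\phi(x,y):=\sum_j\phi(\mu_j)\psi_j(x)\psi_j(y),\qquad K_\phi^\infty(z):=\frac1{(2\pi)^m}\int_{|\xi|\le1}\phi(|\xi|^2)e^{iz\cdot\xi}\,d\xi .
\]
The covariance kernel of $u$ is $K_1$. In normal coordinates, uniformly in their center,
\begin{equation}\label{eq:hor}
K_\phi(x,y)\to K_\phi^\infty(x-y)\quad\text{in } C^\infty_{\rm loc}.
\end{equation}
For $\phi=1$, locally uniform convergence is H\"ormander's theorem \cite{H}. By \eqref{eq:bessel}, every derivative of $K_\phi$ is $O(\sup|\phi|)$, so the convergence holds in $C^\infty_{\rm loc}$. Polynomial $\phi$ are obtained by applying $\Delta_x$, and continuous $\phi$ by uniform approximation. For $\phi=1$ we also use the following rate \cite{X}, recalled in \cite[\S3.1]{N}: at $x=y=0$, each derivative of the difference in \eqref{eq:hor} is $O(\lambda^{-1})$, uniformly in the center.

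Let $\tau_\phi(a,b)$ be the supremum of $|\pa_x^\alpha\pa_y^\beta K_\phi|$ on $B(a,R+2)\times B(b,R+2)$, over $|\alpha|,|\beta|\le k$. Put $\tau:=\tau_1$.

\begin{lemma}\label{le:tau}
{\rm(a)} We have $\sum_b\tau(a,b)^2\le C$ and
\[
\lim_{T\to\infty}\ \limsup_{\lambda\to\infty}\ \sup_a\sum_{\dist(a,b)>T}\tau(a,b)^2=0 .
\]
{\rm(b)} If $\phi\in C_c^\infty((-1,1))$, then $\tau_\phi(a,b)\le C\la a,b\ra^{-A}$.
\end{lemma}

\begin{proof}
(a) Apply \eqref{eq:ell} in both variables. This bounds $\tau(a,b)^2$ by finitely many integrals of $K_\phi^2$ over $B(a,R+3)\times B(b,R+3)$, with $\phi(t)=t^i$. By orthonormality, \eqref{eq:hor} and Plancherel's theorem,
\[
\int_MK_\phi(x,y)^2dy=K_{\phi^2}(x,x)\to K^\infty_{\phi^2}(0)=\int_{\bR^m}(K_\phi^\infty)^2
\]
uniformly in $x$. This gives the first claim. Subtracting the integral over $B(x,T)$, to which \eqref{eq:hor} applies, gives the second.

(b) As in \cite{CGT}, write $\phi(\Delta)=\int F(t)\cos(t\sqrt\Delta)\,dt$ with $F$ a Schwartz function. The operators $\cos(t\sqrt\Delta)$ are contractions and propagate at unit speed. Hence $\phi(\Delta)$ has norm $O((1+r)^{-A})$ between the $L^2$ spaces of two sets at distance $r$. Apply this to the functions $t^i\phi(t)$, and use \eqref{eq:ell} in each variable.
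\end{proof}

Fix $\theta\in C_c^\infty((-1,1))$ with $0\le\theta\le1$ and $\theta=1$ on $[0,\frac12]$. Let $\eta$ and $Z_a$, $a\in\eA$, be independent centered Gaussian vectors in $\bU$. Here $\eta$ is standard and $Z_a$ has covariance operator $\theta(\Delta)\one_{Q_a}\theta(\Delta)$. Put
\[
Z:=\sum_aZ_a,\qquad \Xi:=(1-\theta(\Delta)^2)^{1/2},\qquad Y:=\Xi\eta .
\]
Then $Z$ has covariance kernel $K_{\theta^2}$, and we may take $u=Y+Z$. By \eqref{eq:weak}, $\|Y\|_a$ and $\|Z\|_a$ have bounded moments of each order. The variance of $\Delta^iZ_b(x)$ is $\int_{Q_b}K_\phi(x,y)^2dy$ with $\phi=t^i\theta$. So \eqref{eq:ell} and Lemma \ref{le:tau}(b) give
\begin{equation}\label{eq:Zb}
\bigl\|\,\|Z_b\|_a\bigr\|_{L^q}\le C\la a,b\ra^{-A}.
\end{equation}

\subsection{The integral formula}
Fix $p\ge1$, take $k=3p$, and let $\eP$ be the space of polynomials of degree $\le k$ on $\bR^m$. Let $y=(y_1,\dots,y_l)$, $l\le p$, be points of $B:=\{|x|\le R+1\}$. Let $\Pi_y:C^k(B)\to\eP$ be the Kergin interpolation operator \cite{K,MM} whose $k+1$ nodes contain each $y_i$ three times, the remaining nodes being $y_1$. We use three of its properties:
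\begin{itemize}
\item $\Pi_y$ is a projection onto $\eP$, bounded uniformly in $y$;
\item $\Pi_yh$ is continuous in $y$;
\item $\Pi_yh$ and $h$ have the same $2$-jet at each $y_i$.
\end{itemize}
We apply $\Pi_y$ to functions on $M$ through normal coordinates at a point $a\in\eA$.

\begin{lemma}\label{le:nd}
The covariance matrices of $\Pi_yu$ and $\Pi_yZ$ lie between $c\one$ and $C\one$, uniformly in $a$ and $y$.
\end{lemma}

\begin{proof}
If $\ell\ne0$ is a linear form on $\eP$, then $D=\ell\circ\Pi_y$ is a nonzero distribution with compact support. By \eqref{eq:hor}, the variance of $Du$ or $DZ$ tends to $(2\pi)^{-m}\int_{|\xi|\le1}\phi(|\xi|^2)|\widehat D(\xi)|^2d\xi$, with $\phi=1$ or $\theta^2$. The convergence is uniform in $y$ and $|\ell|=1$. The limit is continuous in $(y,\ell)$, and it is positive because $\widehat D$ is entire. We conclude by compactness.
\end{proof}

In particular the gradients of $u$ and $Z$ are nondegenerate at each point. Hence $u$, and $f+Z$ for each $f\in\bU$, are almost surely Morse.

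For distinct $y_1,\dots,y_l$ the linear conditions $\nabla P(y_i)=0$ on $\eP$ are independent. We can therefore define a measure on $\eP$, invariant under $P\mapsto-P$, by
\[
d\nu_y(P):=\prod_{i}|\det\nabla^2P(y_i)|\,\delta_0(\nabla P(y_i))\,dP .
\]
By the coarea formula, $\int_{B^l}d\nu_y\,dy$ is $dP$ times the number of $l$-tuples of distinct nondegenerate critical points of $P$ in $B$. B\'ezout's theorem then gives the following bound, in the spirit of \cite{GS}:
\begin{equation}\label{eq:bez}
\int_{B^l}\int_{\eP}F\,d\nu_y\,dy\le k^{ml}\int_{\eP}F\,dP,\qquad F\ge0 .
\end{equation}

Let $\rho_l$ be the density of the $l$-th factorial moment measure of the critical set of $u$ or of $f+Z$. The Kac--Rice formula \cite[Thm. 6.3]{AW} involves only the $2$-jets at the points $y_i$. In the chosen coordinates it therefore reads
\begin{equation}\label{eq:kr}
\rho_l(y)=\int_\eP\pi\,d\nu_y,
\end{equation}
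where $\pi$ is the probability density of the interpolant. The interpolant may use additional points. If the points form several groups in different charts, the same formula holds with the product of the measures $\nu$ and the joint density of the interpolants, whenever this density exists.

For $f\in\bU$ put
\[
G(f):=\bE N(f+Z),\qquad S(f):=\var N(f+Z).
\]

\begin{lemma}\label{le:smooth}
We have $\|N_a\|_{L^p}\le C$ for each $p$. The function $G$ is even and $C^2$, and $S$ is $C^1$. For suitable $k$, $R$, and with $\Lambda_a:=(1+\|f\|_a)^{C}$,
\begin{align*}
|G''(f)(h,h')|&\le C\sum_a\Lambda_a\|h\|_a\|h'\|_a,\\
|S'(f)h|&\le C\sum_{a,b}\la a,b\ra^{-m-1}\Lambda_a\Lambda_b\|h\|_a .
\end{align*}
\end{lemma}

\begin{proof}
The density of $\Pi_y(f+Z)$ is $\pi_y(P-\Pi_yf)$, where $\pi_y$ is that of $\Pi_yZ$. By Lemma \ref{le:nd}, this density and its first two derivatives in $P$ are bounded by
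\[
F_a(P):=C\exp\bigl(-c(|P|-C\|f\|_a)_+^2\bigr).
\]
This function does not depend on $y$, and its integral is at most $C\Lambda_a$. By \eqref{eq:bez} and \eqref{eq:kr} we get $\bE N_a(f+Z)^p\le C\Lambda_a$. Taking $f=Y$ gives the first claim.

Differentiating under the integral bounds the first two derivatives of $\int_{Q_a}\rho_1$ by $C\Lambda_a\|h\|_a$ and $C\Lambda_a\|h\|_a\|h'\|_a$. This gives the bound on $G''$. Evenness of $G$ follows from the symmetry of $Z$.

Next,
\[
S=G+\sum_{a,b}\int_{Q_a\times Q_b}(\rho_2-\rho_1\otimes\rho_1).
\]
When $\dist(a,b)\le R$, the preceding argument bounds the derivatives of both parts of the $(a,b)$ term. When $\dist(a,b)>R$, with $R$ a large constant, use one-point interpolants in the charts at $a$ and $b$. Their cross covariance is $O(\la a,b\ra^{-m-1})$ by Lemma \ref{le:tau}(b). So their joint density differs from the product of its marginals by at most $C\la a,b\ra^{-m-1}e^{-c|P|^2-c|P'|^2}$, and the same holds for the first derivatives. By \eqref{eq:bez}, the derivative of the $(a,b)$ term is at most $C\la a,b\ra^{-m-1}\Lambda_a\Lambda_b(\|h\|_a+\|h\|_b)$.
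\end{proof}

\section{The proof of Theorem \ref{th:mean}}\label{s:mean}

\subsection{Linearizing the Kac--Rice density}
In an orthonormal frame at $x$, put $Jh(x):=(\nabla h,\nabla^2h)\in\bR^m\oplus\eS_m$. The covariance of $Ju(x)$ is $\Sigma(x)=\sum_jJ\psi_j\otimes J\psi_j$. The Kac--Rice formula gives
\begin{equation}\label{eq:Phi}
\bE N=\int_M\Phi(\Sigma(x))\,dx,\qquad\Phi(\Sigma):=\int_{\eS_m}|\det X|\,\pi_\Sigma(0,X)\,dX,
\end{equation}
where $\pi_\Sigma(w,X)$ is the centered Gaussian density with covariance $\Sigma$. The function $\Phi$ is smooth and $O(m)$-invariant on positive definite $\Sigma$.

By the rate quoted after \eqref{eq:hor}, $\Sigma(x)=\Sigma_0+O(\lambda^{-1})$ uniformly. Under $\Sigma_0$ the components $w$ and $X$ are independent, and
\[
\bE w_iw_j=\frac{\omega\,\delta_{ij}}{m+2},\qquad\bE X_{ij}X_{kl}=\frac{\omega(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})}{(m+2)(m+4)} .
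\]
Hence $\Phi(\Sigma_0)=C(m)\omega$.

The differential $\Phi'(\Sigma_0)$ is given by an $O(m)$-invariant quadratic form
\[
\mathsf q(w,X)=\alpha|w|^2+\beta\tr X^2+\gamma(\tr X)^2 ,
\]
in the sense that $\Phi'(\Sigma_0)\Sigma$ is the expectation of $\mathsf q$ under $\Sigma$. Multiplying $w$ by $t>0$ multiplies $\Phi$ by $t^{-m}$, and multiplying $X$ by $t$ multiplies $\Phi$ by $t^m$. Under $\Sigma_0$ we have $\bE|w|^2=\frac{m\omega}{m+2}$ and $\bE\tr X^2=\bE(\tr X)^2=\frac{m\omega}{m+4}$. Differentiating at $t=1$, we find
\[
\alpha=-\frac{m+2}2C(m),\qquad\beta+\gamma=\frac{m+4}2C(m),\qquad\Phi'(\Sigma_0)\Sigma_0=0 .
\]

The Ricci curvature is $O(\lambda^{-2})$, so Bochner's formula gives $\int|\nabla^2\psi_j|^2=\mu_j^2+O(\lambda^{-2})$. Also $\int|\nabla\psi_j|^2=\mu_j$ and $\int(\Delta\psi_j)^2=\mu_j^2$. Therefore
\begin{equation}\label{eq:varpi}
\int_M\mathsf q(J\psi_j)=C(m)\varpi(\mu_j)+O(\lambda^{-2}),\qquad\varpi(t):=\frac{(m+4)t^2-(m+2)t}{2}.
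\end{equation}
Taylor's formula in \eqref{eq:Phi} now yields
\[
\bE N=C(m)\Bigl(\omega V+\sum_j\varpi(\mu_j)\Bigr)+O(\lambda^{m-2}).
\]

The key point is that $\varpi(1)=1$. The function $1-\varpi$ vanishes at the edge of the spectral window, so its trace is more regular than $d(L)$. Lemma \ref{le:trace} shows that
\[
\sum_j(1-\varpi(\mu_j))=\omega V+O(\lambda^{m-2}).
\]
The last two formulas prove Theorem \ref{th:mean}.\qed

\subsection{A lower bound for the variance}
Give $\xi_j$ variance $s$, and differentiate $\bE N$ at $s=1$ in two ways: through the Gaussian density, and through \eqref{eq:Phi}. Using \eqref{eq:varpi}, we get
\[
\tfrac12\bE\bigl(N(\xi_j^2-1)\bigr)=\int_M\Phi'(\Sigma(x))(J\psi_j\otimes J\psi_j)\,dx=C(m)\varpi(\mu_j)+O(\lambda^{-1}).
\]
The variables $(\xi_j^2-1)/\sqrt2$ are centered and orthonormal. By Bessel's inequality,
\[
\var N\ge2C(m)^2\sum_j\varpi(\mu_j)^2-o(V).
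\]
By Weyl's law, the average of $\mu_j^i$ tends to $\frac{m}{m+2i}$. Hence
\begin{equation}\label{eq:low}
\liminf_{L\to\infty}\frac{\var N}{d(L)}\ge\frac{2m(m^2+6m+16)}{(m+4)(m+6)(m+8)}\,C(m)^2 .
\end{equation}
If $\mu_j\le\frac12$, then $\xi_j=(Z,\psi_j)$ is independent of $Y$. Applying Bessel's inequality to $N-\bE(N|Y)$ with these indices only, we also obtain
\begin{equation}\label{eq:lowS}
\bar S:=\bE S(Y)\ge cV .
\end{equation}

\section{The proof of Theorem \ref{th:cum}}\label{s:cum}

The cumulant $\kappa_p(N)$ is a fixed linear combination of the factorial cumulants $\int_{M^l}\rho_l^T$, $l\le p$. Here
\[
\rho_p^T(x):=\sum_{\mathcal J}(-1)^{|\mathcal J|-1}(|\mathcal J|-1)!\prod_{J\in\mathcal J}\rho_{|J|}(x_J),
\]
and $\mathcal J$ runs over the partitions of $\{1,\dots,p\}$. In view of Theorem \ref{th:mean} and \eqref{eq:low}, it suffices to prove that for each $p\ge2$ the quantity $V^{-1}\int_{M^p}\rho_p^T$ has a limit independent of $(M,g)$.

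\subsection{Sums over Eulerian graphs}
The following is a case of the inequality in \cite{MS}. We denote the operator norm of a matrix by $\|-\|$.

\begin{lemma}\label{le:euler}
Consider a connected oriented multigraph without loops, with at least one edge, in which every vertex has even total degree. Attach an $\eA\times\eA$ matrix $\mathsf A_e$ to each edge $e=(e^-,e^+)$, and a function $w_v:\eA\to[-1,1]$ to each vertex $v$. Then for any edge $e_0$,
\[
\Bigl|\sum_{(a_v)}\prod_vw_v(a_v)\prod_e\mathsf A_e(a_{e^-},a_{e^+})\Bigr|\le|\eA|^{1/2}\|\mathsf A_{e_0}\|_{HS}\prod_{e\ne e_0}\|\mathsf A_e\|\le|\eA|\prod_e\|\mathsf A_e\| .
\]
\end{lemma}

\begin{proof}
Follow an Euler circuit, transposing matrices when necessary. Suppose it visits $v$ exactly $l$ times. Let $\zeta^1,\dots,\zeta^{l-1}$ be diagonal matrices whose entries are independent and uniform on the unit circle. Attach to the $l$ visits the diagonal matrices
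\[
\zeta^1,\ \dots,\ \zeta^{l-1},\ w_v\overline{\zeta^1\cdots\zeta^{l-1}} .
\]
Do this independently for all vertices, and take the trace of the product of all the matrices along the circuit. Averaging over the phases forces the $l$ indices at $v$ to coincide, so the expected trace is the sum in question. Now use $|\tr(\mathsf A\mathsf B)|\le|\eA|^{1/2}\|\mathsf A\|_{HS}\|\mathsf B\|$.
\end{proof}

\subsection{Clusters}
Given $R$, a \emph{cluster} is a tuple $x_v$ of at most $p$ points of $M$ with diameter $\le R$. Let $a_v\in\eA$ label the cell of its first point, and let $y_v$ be its normal coordinates at $a_v$. Multiply $\Pi_{y_v}u$ by the inverse square root of its covariance. This gives a standard Gaussian vector $X_v$ in $\bR^{\dim\eP}$.

By Lemma \ref{le:nd}, its components have the form $(u,\ell_\alpha(x_v))$, where $|(h,\ell_\alpha(x_v))|\le C\|h\|_{a_v}$ for $h\in\bU$. The cross covariances of two clusters satisfy
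\begin{equation}\label{eq:O}
O_{\alpha\beta}(x_v,x_w):=(\ell_\alpha(x_v),\ell_\beta(x_w)),\qquad|O_{\alpha\beta}(x_v,x_w)|\le C\tau(a_v,a_w).
\end{equation}

We choose radii inductively, starting with $R_0=1$. Given $R=R_i$, let $\ve_i>0$ be small in terms of $R_i$ and $p$, as specified below. By Lemma \ref{le:tau}(a), there is $R_{i+1}\ge2R_i$ such that the bound in \eqref{eq:O} is at most $\ve_i$ whenever $\dist(x_v,x_w)>R_{i+1}$.

For $x\in M^p$ let $i\le\binom p2$ be the least index such that no mutual distance lies in $(R_i,R_{i+1}]$. Being at distance $\le R_i$ is then an equivalence relation among the points. Its classes are clusters, at mutual distances $>R_{i+1}$.

Now fix $i$ and the partition into classes. For each pair within a class, fix also which of the intervals $[0,R_0],(R_0,R_1],\dots,(R_{i-1},R_i]$ contains its distance. The minimality of $i$ is a condition on these last data alone. We have thus partitioned $M^p$ into finitely many sets $\eE$ of the form
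\[
\one_\eE(x)=\prod_v\one_{E_v}(x_v)\prod_{v<w}f(x_v,x_w),\qquad f(x_v,x_w):=\one\{\dist(x_v,x_w)>R_{i+1}\}.
\]
Fix one of them, and put $R=R_i$, $\ve=\ve_i$. For small $\ve$ the vectors $X_v$ have a joint density on $\eE$, so \eqref{eq:kr} applies. In the rest of this section, $C$ is independent of $\ve$ and $R_{i+1}$, while $C'$ may depend on them.

\subsection{Expansion in the cross covariances}
Multiply the cross covariances between $X_v$ and $X_w$ by a parameter $s_{vw}\in[-1,1]$. Insert the expansion \eqref{eq:mehler} of the resulting joint density into \eqref{eq:kr}, for each factor $\rho_{|J|}(x_J)$ of $\rho^T_p$. A cluster that does not meet $J$ is integrated against Lebesgue measure. For small $\ve$ we obtain an absolutely convergent series
\[
\rho_p^T(x;s)=\sum_nc_n(x)\prod_{v<w}s_{vw}^{n_{vw}},\qquad\rho_p^T(x)=\sum_nc_n(x).
\]
We view $n=(n_{vw})$ as a multigraph on the set of clusters, with $|n|$ edges.

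\begin{lemma}\label{le:cn}
{\rm(a)} We have $c_n=0$ unless $n$ is connected and all its degrees are even.

{\rm(b)} The function $c_n$ is a sum of at most $C^{|n|+1}$ terms
\begin{equation}\label{eq:mono}
\prod_vw_v(x_v)\prod_{v<w}\prod_{j=1}^{n_{vw}}O_{\alpha_j\beta_j}(x_v,x_w),\qquad|w_v(x_v)|\le C^{|n|+1}W(y_v).
\end{equation}
Here the indices $\alpha_j,\beta_j$ depend on the pair $v,w$, and $W$ is an integrable function independent of $\lambda$, $n$ and $a_v$.
\end{lemma}

\begin{proof}
(a) Suppose that $s_{vw}=0$ across a splitting of the clusters into two nonempty families. Then every $\rho_{|J|}(x_J;s)$ factors along this splitting, so $\rho_p^T(x;s)=0$. Hence disconnected graphs have zero coefficient. The measures $\nu$ are even, so they annihilate the derivatives of odd order of the Gaussian density. Hence all degrees are even.

(b) The form \eqref{eq:mono} and the number of terms are read off from \eqref{eq:mehler}. By \eqref{eq:cramer} and Lemma \ref{le:nd} we may take
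\[
W(y_v)=\sum_{\mathcal J}\prod_{J\in\mathcal J}\int_\eP e^{-c|P|^2}d\nu_{y_J}(P),
\]
where $\mathcal J$ runs over the partitions of the cluster. This is integrable by \eqref{eq:bez}.
\end{proof}

\begin{lemma}\label{le:bound}
We have $\bigl|\int_\eE c_n\bigr|\le C'(C\ve)^{|n|}V$, with $C,C'$ independent of $n$.
\end{lemma}

\begin{proof}
For a single cluster this follows from the integrability of $W$. Otherwise, consider one term \eqref{eq:mono}, and absorb $\one_{E_v}$ into $w_v$. For each $v$ and $a\in\eA$, choose independently a random cluster $x_v^a$, with law proportional to $|w_v|$ on $\{a_v=a\}$. The mass of $|w_v|$ on this set is at most $C^{|n|+1}$.

The integral is then $C^{|n|+1}$ times the expectation of a sum over $(a_v)$ as in Lemma \ref{le:euler}. The matrices are obtained by evaluating $f$ and $O_{\alpha\beta}$ at $(x_v^a,x_w^b)$. Products below are taken entrywise, and $O^j$ denotes any product of $j$ factors $O_{\alpha\beta}$. The following bounds hold for every choice of the $x_v^a$.
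\begin{itemize}
\item $\|O\|\le C$. Indeed, $O$ is a matrix of inner products, and \eqref{eq:dual} applies.
\item $\|1-f\|\le C'$ and $\|(1-f)O\|\le C'$, since these matrices have bounded entries and boundedly many nonzero entries in each row and column. Hence $\|fO\|\le C'$.
\item $\|fO^j\|\le C\ve^{j-2}$ for $j\ge2$. Indeed, the entries are at most $C\ve^{j-2}\tau(a,b)^2$, so Lemma \ref{le:tau}(a) and Schur's test apply.
\end{itemize}

We represent the factor of the pair $v,w$ by edges as follows. If $j=n_{vw}$ is odd, use one edge $fO^j$. If $j\ge2$ is even, use two parallel edges $fO^{j-1}$ and $O$. If $j=0$, write $f=1-(1-f)(1-f)$, which gives either no edge or two parallel edges.

By Lemma \ref{le:cn}(a), each resulting multigraph is connected and has even degrees. It has at most $p^2$ edges, and the product of their norms is at most $C'\ve^{|n|}$. Lemma \ref{le:euler} finishes the proof.
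\end{proof}

We take $\ve$ so small that $C\ve<\frac12$. The bounds of Lemma \ref{le:bound} are then summable over $n$. It remains to show that $V^{-1}\int_\eE c_n$ has a universal limit for each fixed $n$.

\subsection{Passing to the limit}
Fix $\delta>0$. For the pairs with $n_{vw}>0$, one after another, insert the cutoff $\one\{\dist(x_v,x_w)\le T_{vw}\}$. In the proof of Lemma \ref{le:bound}, put it on the edge of that pair which carries $f$.

The entries of that edge are $O(\tau(a,b))$. So the discarded part has Hilbert--Schmidt norm at most
\[
C'|\eA|^{1/2}\Bigl(\sup_a\sum_{\dist(a,b)>T_{vw}-2}\tau(a,b)^2\Bigr)^{1/2}.
\]
The edges already cut have operator norms bounded in terms of the earlier radii. By the first inequality of Lemma \ref{le:euler} and by Lemma \ref{le:tau}(a), we can choose the $T_{vw}$ successively so that the total error is at most $\delta V$ for all large $\lambda$.

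Since $n$ is connected, the remaining integral is over configurations of bounded diameter. Write it in normal coordinates centered at $x_1$. The coefficient $c_n(x)$ does not depend on the interpolation. It is a Taylor coefficient of the Kac--Rice expression in which the cross covariances of the $2$-jets are multiplied by $s_{vw}$. Thus it is a smooth function of the covariance matrix of the $2$-jets at $x_1,\dots,x_p$.

By \eqref{eq:hor}, $c_n$ converges to its Euclidean counterpart, uniformly in $x_1$ and locally uniformly away from the diagonals. The distances converge uniformly, and their level sets in the limit are null. Finally, the configurations with two points of one cluster within distance $\delta'$ contribute $o(1)V$ as $\delta'\to0$, uniformly in $\lambda$, because $W$ is a fixed integrable function. So the truncated integral, divided by $V$, converges to a Euclidean integral.

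As $\delta$ is arbitrary, $V^{-1}\int_\eE c_n$ converges. For two manifolds of the same dimension we may use the same radii $R_i$ and $T_{vw}$, so the two limits agree. This proves Theorem \ref{th:cum}.\qed

\section{The proof of Theorem \ref{th:llt}}\label{s:llt}

Put $\sigma:=\sigma_L$. By Theorem \ref{th:cum}, $\sigma^2\asymp V$. We will deduce the theorem from the following estimate.

\begin{proposition}\label{pr:char}
For $|t|\le\pi/2$,
\[
\bigl|\bE e^{it(N-\bE N)}-e^{-\sigma^2t^2/2}\bigr|\le C\bigl(V^{1/2}t^2+V|t|^3\bigr)e^{-cVt^2}+\frac CV .
\]
\end{proposition}

\subsection{The conditional mean and variance}
Recall that $G(Y)=\bE(N|Y)$ and $S(Y)=\var(N|Y)$. With $\sigma_G^2:=\var G(Y)$ we have $\sigma^2=\bar S+\sigma_G^2$.

\begin{lemma}\label{le:G}
We have $\var S(Y)\le CV$, and for all real $t$,
\[
\bigl|\bE e^{it(G(Y)-\bE N)}-e^{-\sigma_G^2t^2/2}\bigr|\le CV^{1/2}t^2 .
\]
\end{lemma}

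\begin{proof}
The variables $\Lambda_a=\Lambda_a(Y)$ of Lemma \ref{le:smooth} have bounded moments of each order. By that lemma, \eqref{eq:dual} and \eqref{eq:poinc},
\[
\var S(Y)\le C\,\bE\sum_a\Bigl(\sum_b\la a,b\ra^{-m-1}\Lambda_a\Lambda_b\Bigr)^2\le CV .
\]

Put $F(\eta):=G(\Xi\eta)$. In the same way,
\begin{equation}\label{eq:hess}
\|\nabla^2F(\eta)h\|^2\le C\sum_a\Lambda_a^2\|\Xi h\|_a^2,\qquad h\in\bU .
\end{equation}
For fixed $\ell\in\bU$, the function $(\Xi\nabla F,\ell)$ is odd in $\eta$, so it has mean zero. Its gradient is $\nabla^2F\,\Xi\ell$. By \eqref{eq:poinc}, \eqref{eq:hess}, Minkowski's inequality and \eqref{eq:bessel},
\[
\|(\Xi\nabla F,\ell)\|_{L^4}^2\le C\sum_a\|\Xi^2\ell\|_a^2\le C\|\ell\|^2 .
\]
So \eqref{eq:weak} gives $\bE\|\Xi\nabla F\|_a^4\le C$.

With $\eta_s$ as in \eqref{eq:cov}, the Cauchy--Schwarz inequality in \eqref{eq:hess} now gives
\[
\bE\|\nabla^2F(\eta)\nabla F(\eta_s)\|^2\le CV,
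\]
and likewise with $\eta$ and $\eta_s$ exchanged. By \eqref{eq:poinc}, the variable $\Gamma:=\int_0^1(\nabla F(\eta),\nabla F(\eta_s))\,ds$ has variance at most $CV$.

Put $\psi(t):=\bE e^{it(F-\bE F)}$. By \eqref{eq:cov}, $\bE\Gamma=\sigma_G^2$ and $\psi'(t)=-t\,\bE(\Gamma e^{it(F-\bE F)})$. Thus $|\psi'(t)+\sigma_G^2t\psi(t)|\le CV^{1/2}|t|$. Integrating this differential inequality proves the lemma.
\end{proof}

\subsection{Finite range approximation}
From now on, $\|-\|_a$ is the $C^3$ norm on $B(a,2)$.

\begin{lemma}\label{le:stab}
Let $f\in\bU$ and $0<\ve<1$. Outside an event of probability at most $C(1+\|f\|_a)^{m+1}\ve^{1/2}$, we have $N_a(f+Z+h)=N_a(f+Z)$ for all $h$ with $\|h\|_a\le\ve$.
\end{lemma}

\begin{proof}
Put $v:=f+Z$ and $\Lambda:=\|f\|_a+\ve^{-1/(2m+2)}$. We have $\|v\|_a\le\Lambda$ outside an event of probability $O(\ve^{1/2})$. Assume this bound, and suppose that some $h$ changes the count.

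By the implicit function theorem, for some $s\in[0,1]$ the function $v+sh$ has a critical point $x\in\overline{Q_a}$ which is degenerate or lies on $\pa Q_a$. Then each $y$ with $|y-x|<\ve/2$ satisfies $|\nabla v(y)|\le C\Lambda\ve$ and one of the following:
\begin{itemize}
\item $y$ is within $\ve$ of $\pa Q_a$;
\item $\nabla^2v(y)$ has an eigenvalue of modulus at most $C\Lambda\ve$.
\end{itemize}

By Lemma \ref{le:nd}, $(\nabla v(y),\nabla^2v(y))$ is the sum of $(c\gamma,c\gamma_0\one)$ and an independent vector, where $(\gamma,\gamma_0)$ is standard Gaussian in $\bR^{m+1}$. Also, the $\ve$-neighborhood of $\pa Q_a$ has volume $O(\ve)$. Hence the set of such $y\in B(a,2)$ has expected volume at most $C(\Lambda\ve)^{m+1}$. By Markov's inequality, it contains a ball of radius $\ve/2$ with probability at most $C\Lambda^{m+1}\ve$.
\end{proof}

For $r\ge1$ define
\[
N_a^r:=\min\Bigl\{r,\ N_a\Bigl(Y+\sum_{\dist(a,b)\le r}Z_b\Bigr)\Bigr\}.
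\]
Apply Lemma \ref{le:stab} with $f=Y$ and $\ve=r^{-2A}$. Together with \eqref{eq:Zb} and the moment bounds on $N_a$, it gives $\bP(N_a^r\ne N_a)\le Cr^{-A}$. Since $A$ is arbitrary, H\"older's inequality gives
\begin{equation}\label{eq:range}
\|N_a^r-N_a\|_{L^q}\le Cr^{-A}.
\end{equation}

If $a,b,c\in\eA$ have diameter $D\ge5$, one of them is at distance $\ge D/2$ from the other two. For $r=D/5$ the joint cumulant of $N_a^r,N_b^r,N_c^r$ given $Y$ therefore vanishes. By \eqref{eq:range}, that of $N_a,N_b,N_c$ is $O(D^{-A})$ in $L^q$. Summing over $a,b,c$, we obtain
\begin{equation}\label{eq:k3}
\|\kappa_3(N|Y)\|_{L^q}\le CV .
\end{equation}

From now on, put
\[
r:=V^{1/(16(m+1))},\qquad\widetilde N:=\sum_aN_a^r,\qquad\tilde\kappa_j:=\kappa_j(\widetilde N|Y).
\]
By \eqref{eq:range}, $\|\widetilde N-N\|_{L^q}=O(V^{-A})$. Hence $\bP(\widetilde N\ne N)=O(V^{-A})$. Likewise $\tilde\kappa_1,\tilde\kappa_2,\tilde\kappa_3$ differ from $G(Y)$, $S(Y)$, $\kappa_3(N|Y)$ by $O(V^{-A})$ in $L^q$.

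\subsection{Proof of Proposition \ref{pr:char} for $|t|\le V^{-1/4}$}
Given $Y$, the variables $N_a^r$ are bounded by $r$ and have a dependency graph of degree $O(r^m)$. By \eqref{eq:fmn}, $|\tilde\kappa_j|\le j!\,V(CV^{1/16})^j$. The cumulant series therefore converges for $|t|\le V^{-1/4}$. Its terms of order $j\ge4$ contribute $O(V^{5/4}t^4)=O(V|t|^3)$. Thus
\[
\bE(e^{it\widetilde N}|Y)=\exp\bigl(it\tilde\kappa_1-\tfrac12\tilde\kappa_2t^2+O(\Theta V|t|^3)\bigr),\qquad\Theta:=1+|\tilde\kappa_3|/V .
\]

By \eqref{eq:k3}, $\Theta$ has bounded moments. By Lemma \ref{le:G}, $\|\tilde\kappa_2-\bar S\|_{L^2}\le CV^{1/2}$. In view of \eqref{eq:lowS}, outside an event of probability $O(1/V)$ we have $\tilde\kappa_2\ge\bar S/2\ge cV$ and $\Theta\le V^{1/8}$. In that case $\Theta V|t|^3=o(Vt^2)$, and so
\[
\bigl|\bE(e^{it\widetilde N}|Y)-e^{it\tilde\kappa_1-\bar St^2/2}\bigr|\le C\bigl(|\tilde\kappa_2-\bar S|\,t^2+\Theta V|t|^3\bigr)e^{-cVt^2}.
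\]
Take expectations, and replace $\widetilde N$ by $N$ and $\tilde\kappa_1$ by $G(Y)$ at a cost $O(1/V)$. Lemma \ref{le:G} and the identity $\sigma^2=\bar S+\sigma_G^2$ give the required bound.

\subsection{Creating one pair of critical points}
For larger $t$ we must exclude every lattice constraint other than parity. Let $Z^b:=Z-Z_b+Z_b'$, where $Z_b'$ is an independent copy of $Z_b$.

\begin{lemma}\label{le:pair}
For every $C_1$ there is $c_1>0$ with the following property. If $b\in\eA$, $f\in\bU$, and $\|f\|_a\le C_1\la a,b\ra^{m+1}$ for all $a$, then
\[
\bP\bigl(|N(f+Z)-N(f+Z^b)|=2\bigr)\ge c_1 .
\]
\end{lemma}

\begin{proof}
We first add a function that creates a fold at $b$. Work in normal coordinates at $b$. Let $\varrho$ be a large constant, $\Lambda:=\varrho^{m+2}$ and $T:=\Lambda^4$. The constants below do not depend on $\varrho$. Fix $\vartheta\in C_c^\infty(B(0,3))$ equal to $1$ on $B(0,2)$, and put
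\[
h_0(x):=T\,\vartheta(x/\varrho)\Bigl(\frac{x_1^3}3+\frac{x_2^2+\dots+x_m^2}2\Bigr),\qquad h:=\theta(\Delta)h_0\in\bU .
\]
For any fixed $n$ we have $1-\theta(t)\le(2t)^n$ on $[0,\infty)$. Hence, for large $\lambda$,
\[
\|\Delta^i(h-h_0)\|\le2^n\|\Delta^{n+i}h_0\|\le CT\varrho^{3+m/2-2n},\qquad i\le k'.
\]
Taking $n$ large and using \eqref{eq:ell}, we get $\|h-h_0\|_a\le1$ for all $a$. In particular $\|h\|_a\le C\varrho^{4m+11}$.

Write $f+h+Z=h_0+v$ and $f+h+Z^b=h_0+v'$. The variables $\pa_1v(0)$ and $\pa_1v'(0)$ share a Gaussian summand with bounded mean and variance. Their remaining summands $\pa_1Z_b(0)$ and $\pa_1Z_b'(0)$ are independent of it and of each other. Their variance $\int_{Q_b}|\pa_{x_1}K_\theta(b,y)|^2dy$ lies in $[c,C]$, by \eqref{eq:hor} and $Q_b\supset B(b,\frac12)$. So the event
\[
\pa_1v(0)\ge1,\qquad\pa_1v'(0)\le-1
\]
has probability at least some $p_0>0$ independent of $\varrho$. Also, with probability tending to $1$ as $\varrho\to\infty$, both $v$ and $v'$ have $C^2$ norm at most $\Lambda$ on $B(0,2\varrho)$.

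Assume both events. The critical points of $h_0+v$ in $B(0,2\varrho)$ are the solutions of
\[
Tx_1^2=-\pa_1v(x),\qquad Tx_i=-\pa_iv(x)\quad(i\ge2).
\]
They lie in the cube $\max_i|x_i|\le\Lambda^{-3/2}$, on which $\pa_1v$ varies by less than $\frac12$. Thus $h_0+v$ has none. Those of $h_0+v'$ are the fixed points of the two maps
\[
x\mapsto\bigl(\pm(-\pa_1v'/T)^{1/2},\,-\pa_2v'/T,\dots,-\pa_mv'/T\bigr).
\]
These maps send the cube into itself and have Lipschitz constant $O(1/\Lambda)$. So there are exactly two such points. Hence the counts in the union of the cells with $\dist(a,b)\le\varrho$ are $0$ and $2$.

If $\dist(a,b)>\varrho$, then $\|f+h\|_a\le C\la a,b\ra^{4m+11}$. By Lemma \ref{le:stab} and \eqref{eq:Zb}, the two counts in $Q_a$ differ with probability $O(\la a,b\ra^{-m-1})$. These probabilities sum to $O(1/\varrho)$. So we can fix $\varrho$ such that
\[
\bP\bigl(|N(f+h+Z)-N(f+h+Z^b)|=2\bigr)\ge p_0/2 .
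\]

It remains to remove $h$. Adding $h$ amounts to translating each $Z_a$ by $\theta(\Delta)(\one_{Q_a}h_0)$, and $Z_b'$ by the same vector as $Z_b$. By \eqref{eq:cm}, the probability in the statement is at least $e^{-2\|h_0\|^2}p_0^2/4$. Since $\varrho$ is fixed, $\|h_0\|$ is bounded.
\end{proof}

\subsection{Proof of Proposition \ref{pr:char} for $V^{-1/4}\le|t|\le\pi/2$}
Outside an event of probability $O(1/V)$ we have $\|Y\|^2\le\|\eta\|^2\le2d(L)$. Then \eqref{eq:bessel} gives
\[
\sum_b\sum_a\la a,b\ra^{-m-1}\|Y\|_a^2\le CV .
\]
So at least half of the points $b\in\eA$ satisfy the hypothesis of Lemma \ref{le:pair} with $f=Y$, for a fixed $C_1$. Outside another event of probability $O(1/V)$ we have $\bP(\widetilde N\ne N|Y)\le c_1/4$.

Fix a value of $Y$ outside these events; probabilities are now conditional on it. Among the points $b$ just found, choose a $5r$-separated set $\mathcal B$ with $|\mathcal B|\ge cVr^{-m}\ge cV^{15/16}$. Let $\mathcal F$ be the $\sigma$-algebra generated by the $Z_a$ with $a\notin\mathcal B$. For $b\in\mathcal B$ put
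\[
H_b:=\sum_{\dist(a,b)\le r}N_a^r,\qquad\phi_b:=\bE(e^{itH_b}|\mathcal F).
\]
The variable $\widetilde N-\sum_bH_b$ is $\mathcal F$-measurable. The $H_b$ depend on disjoint sets of the variables $Z_a$. Hence $|\bE(e^{it\widetilde N}|\mathcal F)|=\prod_b|\phi_b|$, and the $\phi_b$ are independent.

Let $H_b'$ be obtained from $H_b$ by replacing $Z_b$ with $Z_b'$. Then $H_b-H_b'$ is the resulting change in $\widetilde N$. It equals $\pm2$ with probability at least $c_1/2$, by Lemma \ref{le:pair}. Therefore
\[
\bE|\phi_b|^2=\bE\cos t(H_b-H_b')\le1-\tfrac{c_1}2(1-\cos2t)\le1-ct^2 .
\]
It follows that $|\bE(e^{it\widetilde N}|Y)|\le\exp(-cV^{15/16}t^2)\le\exp(-cV^{7/16})$.

Averaging over $Y$ gives $|\bE e^{itN}|\le C/V$. The same bound holds for $e^{-\sigma^2t^2/2}$ in this range. This completes the proof of Proposition \ref{pr:char}.\qed

\subsection{Conclusion}
Let $D(t)$ be the left-hand side in Proposition \ref{pr:char}. If $n\equiv\chi(M)\bmod2$, then $N-n$ is even, so
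\[
\bP(N=n)=\frac1\pi\int_{-\pi/2}^{\pi/2}\bE e^{it(N-n)}\,dt .
\]
The Gaussian term in \eqref{eq:llt} equals $\frac1\pi\int_\bR e^{it(\bE N-n)-\sigma^2t^2/2}dt$. The proposition gives $\int_{-\pi/2}^{\pi/2}D(t)\,dt\le C/V$, and \eqref{eq:llt} follows.

For $|t|\le1/V$ we use instead the trivial bound $D(t)\le\sigma^2t^2$. Then
\[
\int_{-\pi/2}^{\pi/2}\frac{D(t)}{|t|}\,dt\le C\bigl(V^{-1/2}+V^{-1}\log V\bigr),
\]
and \eqref{eq:esseen} gives the upper bound in \eqref{eq:be}. By \eqref{eq:llt}, $N$ has an atom of mass at least $c/\sigma$. The normal law has no atoms, which gives the lower bound.\qed

\appendix

\section{Gaussian measures and cumulants}\label{s:gauss}

Let $\eta,\eta'$ be independent standard Gaussian vectors in a Euclidean space, and put $\eta_s:=s\eta+\sqrt{1-s^2}\,\eta'$. For $C^1$ functions whose gradients have polynomial growth, we have the Poincar\'e inequalities \cite{Pi} and the covariance identity (see \cite{Ch}):
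\begin{gather}
\|F(\eta)-\bE F(\eta)\|_{L^q}\le C_q\bigl\|\,\|\nabla F(\eta)\|\,\bigr\|_{L^q},\label{eq:poinc}\\
\cov(F_1(\eta),F_2(\eta))=\int_0^1\bE\bigl(\nabla F_1(\eta),\nabla F_2(\eta_s)\bigr)\,ds .\label{eq:cov}
\end{gather}
The constant $C_q$ does not depend on the dimension.

If $X$ is a centered Gaussian vector with covariance $TT^*$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cm}
\bP(X\in E)\ge e^{-\|h\|^2}\,\bP(X+Th\in E)^2 .
\end{equation}

Let $X_v$ be at most $p$ jointly Gaussian vectors in $\bR^{n_0}$, each with the standard density $\varphi$. Let $e$ run over the unordered pairs of coordinates belonging to different vectors, and let $O_e$ be the corresponding covariance. If $\max|O_e|$ is small in terms of $p$ and $n_0$, the joint density is
\begin{equation}\label{eq:mehler}
\sum_{\bn=(n_e)}\ \prod_e\frac{O_e^{n_e}}{n_e!}\ \prod_v\pa^{\bn_v}\varphi(z_v).
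\end{equation}
Here the entry of the multi-index $\bn_v$ at a coordinate of $X_v$ is the sum of the $n_e$ over the pairs containing that coordinate. This is the Kibble--Slepian formula; it follows by expanding the cross terms in the characteristic function. Cram\'er's inequality for Hermite polynomials and the multinomial theorem give
\begin{equation}\label{eq:cramer}
|\pa^\beta\varphi(z)|\le\sqrt{\beta!}\;e^{-|z|^2/4},\qquad\prod_v\sqrt{\bn_v!}\le(pn_0)^{\sum n_e}\prod_en_e!\,.
\end{equation}
These bounds also justify the expansion.

Let $X_1,\dots,X_n$ be random variables bounded by $b$. Suppose there is a graph on $\{1,\dots,n\}$, with all degrees $<D$, such that any two disjoint subfamilies not joined by an edge are independent. F\'eray, M\'eliot and Nikeghbali \cite[Ch. 9]{FMN} proved that
\begin{equation}\label{eq:fmn}
|\kappa_j(X_1+\dots+X_n)|\le2^{j-1}j^{j-2}\,n\,D^{j-1}b^j .
\end{equation}

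Finally, let $X$ be centered with variance $\sigma^2$, and let $\gamma$ be a standard Gaussian. Esseen's inequality \cite[XVI.3]{F} states that for $T>0$,
\begin{equation}\label{eq:esseen}
\sup_x|\bP(X\le x)-\bP(\sigma\gamma\le x)|\le C\int_{-T}^T\bigl|\bE e^{itX}-e^{-\sigma^2t^2/2}\bigr|\frac{dt}{|t|}+\frac C{\sigma T}.
\end{equation}

\section{A trace estimate}\label{s:trace}

The next lemma is a form of the classical estimate for Riesz means of the spectrum.

\begin{lemma}\label{le:trace}
With $\varpi$ as in \eqref{eq:varpi}, we have $\sum_j(1-\varpi(\mu_j))=\omega V+O(\lambda^{m-2})$.
\end{lemma}

\begin{proof}
Let $s_j$ be the square roots of all the eigenvalues of $\Delta_g$, and put $c_0:=m\omega\vol_g(M)$. Let $\zeta$ be an even Schwartz function whose Fourier transform equals $1$ near $0$ and has sufficiently small support. The subprincipal symbol of $\sqrt{\Delta_g}$ vanishes, so \cite[Prop. 2.1]{DG} gives
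\begin{equation}\label{eq:dg}
\sum_j\zeta(s-s_j)=c_0s^{m-1}+O(s^{m-3})\quad\text{as } s\to+\infty .
\end{equation}
The sum decreases rapidly as $s\to-\infty$. By \cite{H}, the interval $[s,s+1]$ contains $O((1+s)^{m-1})$ of the $s_j$.

Put $F(s):=(1-\varpi(s^2))\one_{\{|s|\le1\}}-e^{-s^2}$. This function is Lipschitz, since $\varpi(1)=1$. It is piecewise smooth with corners only at $\pm1$, and it is $O(s^2)$ at $0$. For $s\ge0$,
\[
\Bigl|F\Bigl(\frac s\lambda\Bigr)-\int F\Bigl(\frac{s+t}\lambda\Bigr)\zeta(t)\,dt\Bigr|\le\frac{C}{\lambda(1+|s-\lambda|)^{m+1}}+\frac{C}{\lambda^2(1+s/\lambda)^{m+1}} .
\]
To see this, use Taylor's formula and the evenness of $\zeta$ for $|t|\le|s-\lambda|/2$, and the Lipschitz bound for the other $t$. The sum of the right-hand side over $s=s_j$ is $O(\lambda^{m-2})$.

Since $F(s)=O(s^2)$, we also have $\int_0^\infty|F(s/\lambda)|(1+s)^{m-3}ds=O(\lambda^{m-2})$, even for $m=2$. So \eqref{eq:dg} gives
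\[
\sum_jF(s_j/\lambda)=c_0\lambda^m\int_0^\infty F(s)s^{m-1}ds+O(\lambda^{m-2}).
\]
By the heat trace expansion, the same formula holds with $e^{-s^2}$ in place of $F$. Add the two formulas and use $\int_0^1\varpi(s^2)s^{m-1}ds=0$.
\end{proof}

\section{The round sphere}\label{s:sphere}

We work with the unscaled unit sphere $S^2$ and harmonics of degree $\le n$, so that $d:=d(L)=(n+1)^2$. The covariance kernel is $F(x\cdot y)$, where $F=\frac1{4\pi}\sum_{l\le n}(2l+1)P_l$ and $P_l$ are the Legendre polynomials. Put $s:=F'(1)$ and $t:=F''(1)$. From $P_l'(1)=\frac12l(l+1)$ and $P_l''(1)=\frac18(l-1)l(l+1)(l+2)$ we find $t/s=(d-4)/6$.

The gradient has covariance $s\one$ and is independent of the Hessian. The Hessian has the form $\left(\begin{smallmatrix}x+y&z\\ z&x-y\end{smallmatrix}\right)$, where $x,y,z$ are independent with variances $s+2t$, $t$, $t$. Since $y^2+z^2$ is exponential with mean $2t$,
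\[
\bE|x^2-y^2-z^2|=\bE\bigl(x^2-2t+4te^{-x^2/2t}\bigr)=s+\frac{4t^{3/2}}{\sqrt{s+3t}} .
\]
The Kac--Rice formula multiplies this by $4\pi/(2\pi s)$. Thus
\[
\bE(\eN_L)=2+\frac{4(d-4)^{3/2}}{3\sqrt{3(d-2)}}=\frac4{3\sqrt3}\,d+2-\frac{20}{3\sqrt3}+o(1).
\]
Hence $C(2)=\frac4{3\sqrt3}$, and the remainder in Theorem \ref{th:mean} does not tend to zero.

\begin{thebibliography}{99}

\bibitem{AGLS} M. Ancona, L. Gass, T. Letendre, M. Stecconi: {\sl Zeros and critical points of Gaussian fields: cumulants asymptotics and limit theorems}, arXiv:2501.10226.

\bibitem{AL} M. Ancona, T. Letendre: {\sl Multijet bundles and application to the finiteness of moments for zeros of Gaussian fields}, Anal. PDE {\bf 18} (2025).

\bibitem{AW} J.-M. Aza\"{\i}s, M. Wschebor: {\sl Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem{CW} V. Cammarota, I. Wigman: {\sl Fluctuations of the total number of critical points of random spherical harmonics}, Stochastic Process. Appl. {\bf 127} (2017).

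\bibitem{CH} Y. Canzani, B. Hanin: {\sl Local universality for zeros and critical points of monochromatic random waves}, Comm. Math. Phys. {\bf 378} (2020).

\bibitem{Ch} S. Chatterjee: {\sl Fluctuations of eigenvalues and second order Poincar\'e inequalities}, Probab. Theory Related Fields {\bf 143} (2009).

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor: {\sl Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. {\bf 17} (1982).

\bibitem{DT} R. L. Dobrushin, B. Tirozzi: {\sl The central limit theorem and the problem of equivalence of ensembles}, Comm. Math. Phys. {\bf 54} (1977).

\bibitem{DG} J. J. Duistermaat, V. Guillemin: {\sl The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. {\bf 29} (1975).

\bibitem{F} W. Feller: {\sl An Introduction to Probability Theory and Its Applications}, vol. II, 2nd ed., Wiley, 1971.

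\bibitem{FMN} V. F\'eray, P.-L. M\'eliot, A. Nikeghbali: {\sl Mod-$\phi$ Convergence: Normality Zones and Precise Deviations}, Springer, 2016; arXiv:1304.2934.

\bibitem{G1} L. Gass: {\sl Cumulants asymptotics for the zeros counting measure of real Gaussian processes}, arXiv:2112.08247.

\bibitem{G2} L. Gass: {\sl Spectral criteria for the asymptotics of local functionals of Gaussian fields and their application to nodal volumes and critical points}, arXiv:2501.07356.

\bibitem{GS} L. Gass, M. Stecconi: {\sl The number of critical points of a Gaussian field: finiteness of moments}, Probab. Theory Related Fields {\bf 190} (2024).

\bibitem{H} L. H\"ormander: {\sl The spectral function of an elliptic operator}, Acta Math. {\bf 121} (1968).

\bibitem{HSW} A. Huang, Z. Su, X. Wang: {\sl A quantitative CLT for the zeros of random trigonometric polynomials}, arXiv:2610.16986.

\bibitem{K} P. Kergin: {\sl A natural interpolation of $C^K$ functions}, J. Approx. Theory {\bf 29} (1980).

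\bibitem{MM} C. A. Micchelli, P. Milman: {\sl A formula for Kergin interpolation in $\bR^k$}, J. Approx. Theory {\bf 29} (1980).

\bibitem{MS} J. A. Mingo, R. Speicher: {\sl Sharp bounds for sums associated to graphs of matrices}, J. Funct. Anal. {\bf 262} (2012).

\bibitem{NS} F. Nazarov, M. Sodin: {\sl On the number of nodal domains of random spherical harmonics}, Amer. J. Math. {\bf 131} (2009).

\bibitem{N} L. I. Nicolaescu: {\sl Critical sets of random smooth functions on compact manifolds}, arXiv:1101.5990.

\bibitem{Ntorus} L. I. Nicolaescu: {\sl Critical points of multidimensional random Fourier series: variance estimates}, arXiv:1310.5571.

\bibitem{Nclt} L. I. Nicolaescu: {\sl A CLT concerning critical points of random functions on a Euclidean space}, arXiv:1509.06200.

\bibitem{Pi} G. Pisier: {\sl Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. {\bf 1206}, Springer, 1986.

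\bibitem{ST} M. Stecconi, A. P. Todino: {\sl Statistics on Yau's conjecture: variance asymptotics}, arXiv:2607.09946.

\bibitem{X} B. Xu: {\sl Derivatives of the spectral function and Sobolev norms of eigenfunctions on a closed Riemannian manifold}, Ann. Global Anal. Geom. {\bf 26} (2004).

\end{thebibliography}
\end{document}
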